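\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}

\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\begin{document}

\title{On the transcendence of nodal sets of automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $u$ be a non-constant Laplace eigenfunction on a hyperbolic manifold of finite volume and dimension $n \geq 2$, bounded if $n=2$. We prove that the nodal set of $u$ contains no piece of a real algebraic hypersurface, apart from hyperplanes in which $u$ is odd. This yields a non-vanishing theorem for class group twists of Maa{\ss} form $L$-functions.
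\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result} Little is known about the shape of the zero set of an individual Laplace eigenfunction. A basic test is whether a given hypersurface can be excluded from it. Bourgain and Rudnick \cite{BoR} asked which hypersurfaces lie in the nodal sets of eigenfunctions with arbitrarily large eigenvalue, and they showed that on a flat torus curvature is an obstruction. For general analytic metrics it is not, by a recent example of Wu and Xiao \cite{WX}. Under dynamical hypotheses, Toth and Zelditch \cite{TZ} proved that the eigenfunctions vanishing on a given hypersurface have density zero; see also \cite{ET}. \\

On hyperbolic manifolds some special hypersurfaces have been treated without discarding a subsequence. Ghosh, Reznikov and Sarnak \cite[Section 2.2]{GRS} showed that an even Hecke--Maa{\ss} cusp form for ${\rm SL}_2(\ZZ)$ cannot vanish on a segment of a geodesic or a horocycle. Jung \cite{Ju} obtained lower bounds for restrictions to closed horocycles and, on compact surfaces, to circles. Judge and Mondal \cite{JM} proved that only finitely many totally geodesic hypersurfaces occur in nodal sets. All these hypersurfaces are orbits of groups of isometries. To our knowledge it has remained open whether a Maa{\ss} form can vanish on a general ellipse, say. \\

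In this paper we settle the question for all algebraic hypersurfaces, in every dimension and for every eigenvalue. By an \emph{algebraic hypersurface} in hyperbolic space $\HH^n$ we mean a non-empty connected real analytic submanifold $H$ of codimension one, however small, that lies in the zero set of a polynomial not vanishing identically on $\HH^n$. A function $f$ on $H$ is \emph{algebraic} if $P(x, f(x)) = 0$ on $H$ for some polynomial $P$ that does not vanish identically on $H \times \RR$. The hyperboloid, the ball and the upper half-space are birationally equivalent, so any of these models may be used.

\begin{theorem}\label{thm1} Let $n \geq 2$, let $\Gamma$ be a lattice in the isometry group of $\HH^n$, and let $u$ be a non-constant, real-valued, $\Gamma$-invariant Laplace eigenfunction. If $n=2$, assume that $u$ is bounded. Let $H \subseteq \HH^n$ be an algebraic hypersurface such that $u|_H$ is algebraic. Then $H$ is totally geodesic. If $u$ vanishes on $H$, or if $n = 2$, then $u$ is odd with respect to the reflection in $H$.
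\end{theorem}

Constants are algebraic, so the theorem applies to all level sets. For $n \geq 3$ there is no growth condition, and Eisenstein series are included. The group cannot be dispensed with, since spheres and horospheres are nodal for suitable eigenfunctions on $\HH^n$. \\

As in the work of Pila and Zannier \cite{PZ}, the absence of algebraic arcs can be combined with the Pila--Wilkie counting theorem.

\begin{cor}\label{cor1} Let $u \neq 0$ be a real-valued even Maa{\ss} cusp form for ${\rm SL}_2(\ZZ)$, let $K$ be a compact subset of the upper half-plane, and let $\varepsilon > 0$. Uniformly in $c \in \RR$ and $X \geq 1$, the number of CM points $z \in K$ of discriminant $|D| \leq X$ with $u(z) = c$ is $O_{u, K, \varepsilon}(X^{\varepsilon})$.
\end{cor}

For a fundamental discriminant $D < 0$ and a character $\chi$ of the class group ${\rm Cl}(D)$, let $\theta_{\chi}$ be the associated theta series.

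\begin{cor}\label{cor2} Let $u$ be an even Hecke--Maa{\ss} cusp form for ${\rm SL}_2(\ZZ)$, let $\varepsilon > 0$, and let $|D|$ be sufficiently large in terms of $u$ and $\varepsilon$. For every subgroup $C \subseteq {\rm Cl}(D)$ with $|C| \geq |D|^{\varepsilon}$ there is a character $\chi$ of ${\rm Cl}(D)$ such that
$$\chi|_C \neq 1 \quad \text{and} \quad L(1/2, u \times \theta_{\chi}) \neq 0.$$
\end{cor}

The method of Michel and Venkatesh \cite{MV} turns a bound $L(1/2, u \times \theta_{\chi}) \ll |D|^{\vartheta}$ into the same conclusion for $|C| \geq |D|^{\vartheta + \varepsilon}$. Corollary \ref{cor2} therefore reaches, unconditionally, the range that this method gives under the Lindel\"of hypothesis. \\

The theorem has three limitations. It says nothing about non-algebraic hypersurfaces, so it answers the question of Bourgain and Rudnick only in the algebraic category. It does not cover algebraic subsets of higher codimension. Finally, Eisenstein series are excluded when $n = 2$.

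\subsection{An informal overview} Every eigenfunction extends holomorphically to a fixed complex neighbourhood $\Xi$ of $\HH^n$, the crown domain of Akhiezer and Gindikin \cite{AG}. Suppose that $u$ vanishes on $H$. Then it vanishes on a component of $Z \cap \Xi$, where $Z$ is the complexification of $H$. An algebraic variety cannot stay inside $\Xi$, and we study what happens where $Z$ crosses the boundary.

Through a generic boundary point there is a complex null line, along which the singularities of $u$ propagate. If $Z$ is transversal to this line, then the vanishing of $u$ on $Z$ removes the singularity, and $u$ continues across the boundary. This is Lemma \ref{lem2}, a variant of Zerner's extension theorem \cite{Ze} in which the Cauchy problem is replaced with a Goursat problem. For $n \geq 3$ such a continuation is impossible, because $\Gamma$ has dense orbits on the boundary (Lemma \ref{lem4}). Hence $Z$ is tangent to the null lines along a real hypersurface of $Z$. Differentiating this condition twice shows that $H$ is totally geodesic (Lemma \ref{lem3}).

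The case $n=2$ is different. The crown is a bidisc, $\Gamma$ acts properly on the generic part of its boundary, and $Z$ may leave through the distinguished torus. In the last situation $Z$ is the graph of a map $S$ between two boundary arcs of $\HH^2$, in the spirit of Lewy's reflection laws \cite{Le}. We magnify near a point $x$ of the first arc. In the limit $S$ becomes affine, and we obtain an isometry $\sigma$ with $u \circ \sigma = -u$ and $\sigma(x) = S(x)$. There are only countably many such $\sigma$, so one of them agrees with $S$. Magnification arguments of this kind are familiar from rigidity theory, see for instance \cite{Sc}.

\subsection{Notation} We write $\Delta u + \lambda u = 0$. On $V = \RR^{n+1}$ we use the form $\ip{x}{y} = -x_0y_0 + x_1y_1 + \ldots + x_ny_n$, extended \emph{bilinearly} to $V_{\CC}$, and we realize $\HH^n$ as $\{x \in V \mid \ip{x}{x} = -1,\, x_0 > 0\}$. For $z \in V_{\CC}$ the letters $x, y$ denote its real and imaginary part. The upper and lower half-planes are $\HH$ and $\HH^-$, and $\overline{\HH^-}$ is the closure of $\HH^-$ in the Riemann sphere. Implied constants may depend on $u$ and $H$.

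\section{Passing to the complex domain}

\subsection{The crown} For $n \geq 3$ let
$$Q := \{z \in V_{\CC} \mid \ip{z}{z} = -1\}, \qquad \Xi := \{z \in Q \mid \ip{x}{x} < 0, \, x_0 > 0\}.$$
The equation of $Q$ reads $\ip{y}{y} = 1 + \ip{x}{x}$, $\ip{x}{y} = 0$. Thus $\Xi$ consists of the points $e\cos\theta + i e' \sin\theta$, where $e \in \HH^n$, $e' \perp e$ is a real unit vector and $0 \leq \theta < \pi/2$. In particular $\Xi$ is connected. Its boundary in $Q$ is contained in $B \cup iV$, where
$$B := \{z \in Q \mid \ip{x}{x} = 0, \, x_0 > 0\}.$$
Near a point of $B$ the domain $\Xi$ is given by $\rho < 0$, where
\begin{equation}\label{rho}
\rho(z) := \ip{x}{x}, \qquad d\rho(\zeta) = 2\Re \ip{x}{\zeta}.
\end{equation}
For $z \in B$ the vector $x$ is a non-zero null vector in $T_zQ = z^{\perp}$. The form $\ip{\cdot}{\cdot}$ is non-degenerate on $T_zQ$, so $B$ is a smooth real hypersurface of $Q$. The same form defines a holomorphic metric on $Q$, whose Laplacian extends $\Delta$.

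By a theorem of Helgason \cite{He}, every eigenfunction on $\HH^n$ is obtained by applying an analytic functional on the sphere $\{b \in V \mid \ip{b}{b} = 0,\, b_0 = 1\}$ to the kernel $(-\ip{z}{b})^{-s}$, for a suitable $s \in \CC$. Since $-\ip{z}{b}$ has positive real part for $z \in \Xi$, every eigenfunction extends holomorphically to $\Xi$; see also \cite{KS}. We denote the extension by the same letter. By the identity theorem it inherits the differential equation and the invariance under $\Gamma$. \\

For $n = 2$ we use other coordinates and put
$$Q := \CC^2, \qquad \Xi := \HH \times \HH^-,$$
with $\HH$ embedded by $z \mapsto (z, \bar{z})$. In the disc model the Poisson kernel continues to the bidisc as $(1-zw)^s(1 - z/b)^{-s}(1 - wb)^{-s}$, where $|b|=1$. So again every eigenfunction $v$ has a holomorphic extension $v(z, w)$ to $\Xi$.

\subsection{The complex hypersurface}\label{secZ} Let $u$ and $H$ be as in Theorem \ref{thm1}, and let $Z$ be the Zariski closure of $H$ in $Q$. As $H$ is connected and analytic, $Z$ is irreducible of dimension $n-1$. Let $P(z, T)$ be a polynomial relation for $u|_H$. Passing to its squarefree part over the function field of $Z$, we can assume that neither its leading coefficient nor its discriminant in $T$ vanishes identically on $Z$.

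Let $Z^{\ast}$ be a non-empty Zariski open subset of the smooth locus of $Z$ on which these two functions have no zeros; we will impose further Zariski open conditions later. Then $Z^{\ast}$ is a connected complex manifold that meets $H$. Let $\Omega$ be a connected component of $Z^{\ast} \cap \Xi$ that meets $H$.

\begin{lemma}\label{lem1} {\rm (a)} The set $\Omega$ is not dense in $Z^{\ast}$. \\
{\rm (b)} Let $p \in Z^{\ast}$ be a boundary point of $\Omega$. Then $p \in \partial\Xi$. If $U$ is a sufficiently small neighbourhood of $p$ in $Q$ and $Z \cap \Xi \cap U$ is connected, then $u$ agrees on this set with a function holomorphic on $U$.
\end{lemma}

\textbf{Proof.} (a) There is a linear form $\ell$ that is non-constant on $Z$ and has positive real part on $\Xi$. For $n=2$ we take $-iz$. For $n \geq 3$ we take $-\ip{z}{e}$ with a suitable $e \in \HH^n$, which exists because $\HH^n$ spans $V$. The set $\ell(Z^{\ast})$ is constructible and infinite, hence cofinite in $\CC$. So $\{\Re \ell < 0\}$ is a non-empty open subset of $Z^{\ast}$ disjoint from $\Omega$.

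(b) Since $\Omega$ is open and closed in $Z^{\ast} \cap \Xi$, we have $p \not\in \Xi$. The manifold $H \cap \Omega$ is totally real of maximal dimension in $\Omega$, so that $P(z, u(z)) = 0$ throughout $\Omega$. Near $p$ the roots of $P$ are distinct holomorphic functions on $Z$. The connected set $Z \cap \Xi \cap U$ meets $\Omega$ and therefore lies in $\Omega$. On it $u$ agrees with one of the roots, which we extend from $Z$ to $U$. \hfill $\square$

\section{Key lemmas on the boundary behaviour}\label{key}

The proof of Theorem \ref{thm1} rests on four lemmas, which we state here and prove in Sections \ref{sec7}--\ref{sec10}. The first three concern $n \geq 3$.

\begin{lemma}\label{lem2} Let $p = x + iy \in Z^{\ast} \cap B$ and suppose that $x \not\in T_pZ$. Suppose that $u$ agrees on $Z \cap \Xi$, near $p$, with a function holomorphic in a neighbourhood of $p$. Then $u$ extends holomorphically to a neighbourhood of $p$ in $Q$.
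\end{lemma}

\begin{lemma}\label{lem3} Suppose that $\ip{\cdot}{\cdot}$ is non-degenerate on $T_zZ$ for all $z \in Z^{\ast}$. Let $\Sigma \subseteq Z^{\ast} \cap B$ be a smooth real hypersurface of $Z^{\ast}$ such that $x \in T_zZ$ for all $z = x+iy \in \Sigma$. Then $H$ is totally geodesic.
\end{lemma}

\begin{lemma}\label{lem4} A non-constant $\Gamma$-invariant holomorphic function on $\Xi$ does not extend holomorphically across any point of $B$.
\end{lemma}

Now let $n = 2$ and $\lambda > 0$. For $M > 0$ let $\mathcal{E}_M$ be the set of complex-valued solutions of $\Delta v + \lambda v = 0$ on $\HH$ with $|v| \leq M$. By elliptic regularity it is compact in the topology of locally uniform convergence, and all derivatives of $v$ depend continuously on $v \in \mathcal{E}_M$. We put
$$A_v(z, w) := \frac{\partial v}{\partial z}(z, w), \qquad (z, w) \in \HH \times \HH^-,$$
and note that
\begin{equation}\label{equiv}
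A_{v \circ g}(z, w) = g'(z) A_v(gz, gw), \qquad g \in {\rm PSL}_2(\RR).
\end{equation}

\begin{lemma}\label{lem5} {\rm (a)} The function $(v, z, w) \mapsto (\Im z) A_v(z, w)$ extends to a bounded continuous function on $\mathcal{E}_M \times \HH \times \overline{\HH^-}$. \\
{\rm (b)} If $v \in \mathcal{E}_M$ is real-valued and $A_v(z, \infty) = 0$ for all $z \in \HH$, then $v = 0$.
\end{lemma}

\textbf{Remark.} The group enters only in Lemma \ref{lem4}. Part (a) of Lemma \ref{lem5} comes from a mean square bound for Taylor coefficients, of a type well known in the theory of automorphic forms, cf.\ \cite{BeR}.

\section{Proof of Theorem \ref{thm1} for $n \geq 3$}

At a point of $H$ that is smooth on $Z$ we have $T_zZ = T_zH \otimes \CC$, and $\ip{\cdot}{\cdot}$ is non-degenerate on this space. We can therefore choose $Z^{\ast}$ so that $\ip{\cdot}{\cdot}$ is non-degenerate on all its tangent spaces.

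The real algebraic set $Z \cap iV$ has dimension at most $n-1$. Its real codimension in $Z$ is thus at least $n - 1 \geq 2$, and $Z^{\ast} \setminus iV$ is connected and dense in $Z^{\ast}$. By Lemma \ref{lem1}(a), $\Omega$ is a proper open subset of $Z^{\ast} \setminus iV$, so it has a boundary point $p$ there. By Lemma \ref{lem1}(b) we have $p = x + iy \in B$.

The orthogonal complement of $T_pZ$ in $T_pQ$ is a non-degenerate line, which cannot contain the null vector $x$. By \eqref{rho}, $d\rho$ does not vanish on $T_pZ$. Hence $p$ has arbitrarily small neighbourhoods $U$ such that $\Sigma := Z \cap B \cap U$ is a smooth real hypersurface of $Z^{\ast}$ and $Z \cap \Xi \cap U$ is connected. By Lemma \ref{lem1}(b), $u$ agrees on the latter set with a function holomorphic on $U$.

If $\Re z \not\in T_zZ$ for some $z \in \Sigma$, then Lemma \ref{lem2} extends $u$ across $z$, contrary to Lemma \ref{lem4}. So Lemma \ref{lem3} applies, and $H$ is totally geodesic. Let $\sigma$ be the reflection in $H$. If $u$ vanishes on $H$, then the eigenfunction $u + u \circ \sigma$ has zero Cauchy data on $H$ and vanishes identically. \hfill $\square$

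\section{Proof of Theorem \ref{thm1} for $n=2$}

As $u$ is bounded and non-constant, we have $\lambda > 0$. Its constant term at a cusp is a bounded solution of $y^2 f'' + \lambda f = 0$, hence zero. So $u$ tends to zero in the cusps, if there are any.

We call $x \in \RR$ \emph{admissible} if the ray $\{x + it \mid 0 < t \leq 1\}$ is bounded modulo $\Gamma$. Every open interval contains the limit set of a Schottky subgroup of $\Gamma$, and hence uncountably many admissible points.

We write $\iota(z) = -\bar{z}$ and $\tilde{u} = u \circ \iota$, so that $\tilde{u}(z, w) = u(-w, -z)$.

\subsection{Finding a boundary arc} We choose $Z^{\ast}$ so that both $z$ and $w$ are local coordinates and $z \neq w$ at each of its points. A countable set does not disconnect a surface, so by Lemma \ref{lem1}(a) the boundary of $\Omega$ in $Z^{\ast}$ is uncountable. At each of its points at least one of $z$, $w$ is real. There are two possibilities. \\

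\emph{Case I:} At some boundary point exactly one coordinate is real. Replacing $(u, H, \Gamma)$ with $(\tilde{u}, \iota H, \iota \Gamma \iota)$ if necessary, we can assume that it is $z$. Near this point $Z$ is a graph $w = S(z)$, where $S$ is holomorphic near a real interval $I$ and takes values in a compact subset of $\HH^-$. \\

\emph{Case II:} Both coordinates are real at all boundary points. We pick a non-isolated boundary point and write $Z$ near it as $w = S(z)$. Then $S$ is real on a set of real numbers with an accumulation point, hence on a real interval $I$. Its derivative does not vanish, and it sends some nearby points of $\HH$ to $\HH^-$. Thus $S' < 0$ on $I$. \\

In both cases $Z \cap \Xi$ is locally a half-disc, and $S(x) \neq x$ for $x \in I$. By Lemma \ref{lem1}(b), after shrinking $I$, the function $u(z, S(z))$ extends holomorphically across $I$. Differentiating it and writing $R = -S$, we obtain
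\begin{equation}\label{basic}
A_u(z, S(z)) + R'(z) A_{\tilde{u}}(R(z), -z) = O(1)
\end{equation}
for $z \in \HH$ near $I$.

\subsection{Magnification} We fix an admissible $x \in I$ and put $g_t(\zeta) = x + t\zeta$. For fixed $\zeta \in \HH$ we substitute $z = g_t\zeta$ into \eqref{basic}, multiply by $t$ and let $t \rightarrow 0$. By \eqref{equiv} the first term becomes
$$A_{u \circ g_t}\big(\zeta, g_t^{-1}S(g_t\zeta)\big),$$
and its second argument tends to $\infty$ because $S(x) \neq x$.

In Case I the second term in \eqref{basic} is bounded, by Lemma \ref{lem5}(a). Hence every limit point $v$ of $u \circ g_t$ satisfies $A_v(\cdot, \infty) = 0$, and $v = 0$ by Lemma \ref{lem5}(b). But $x$ is admissible, so some limit point is of the form $u \circ g$ with an isometry $g$. This contradiction rules out Case I.

In Case II we put $h_t(\zeta) = R(x) + R'(x) t \zeta$. The second term becomes
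$$\frac{R'(g_t\zeta)}{R'(x)} A_{\tilde{u} \circ h_t}\big(h_t^{-1} R(g_t\zeta), \, h_t^{-1}(-g_t\zeta)\big).$$
The fraction tends to $1$, the first argument tends to $\zeta$, and the second tends to $\infty$ because $R(x) \neq -x$. By Lemma \ref{lem5}(a), every limit point $(v_1, v_2)$ of $(u \circ g_t, \tilde{u} \circ h_t)$ satisfies $A_{v_1 + v_2}(\cdot, \infty) = 0$, and so $v_1 + v_2 = 0$ by Lemma \ref{lem5}(b). Now $\iota h_t = m g_t$, where
$$m(z) := S(x) + S'(x)(\bar{z} - x)$$
is an orientation reversing isometry independent of $t$. We have shown that
\begin{equation}\label{limit}
u \circ g_t + u \circ m g_t \longrightarrow 0 \qquad (t \rightarrow 0)
\end{equation}
locally uniformly on $\HH$.

\subsection{Producing a symmetry} Let $\Lambda$ be the group of isometries $\sigma$ with $u \circ \sigma = \pm u$, and let $\Lambda^-$ be the subset belonging to the minus sign. The group $\Lambda$ is closed and contains $\Gamma$. By the Borel density theorem its identity component is trivial or ${\rm PSL}_2(\RR)$, and the latter would make $u$ constant. So $\Lambda$ is discrete.

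We claim that there are $\sigma_t \in \Lambda^-$ such that
\begin{equation}\label{sigma}
g_t^{-1} \sigma_t^{-1} m g_t \longrightarrow 1 \qquad (t \rightarrow 0).
\end{equation}
It is enough to find them along a subsequence of any given sequence $t_k \rightarrow 0$. As $x$ is admissible, we can assume $\alpha_k g_{t_k} \rightarrow g$ with $\alpha_k \in \Gamma$. By \eqref{limit} we have $u \circ mg_{t_k} \rightarrow - u\circ g \neq 0$. Since $u$ tends to zero in the cusps, the sequence $mg_{t_k}$ is bounded modulo $\Gamma$, and we can also assume $\beta_k m g_{t_k} \rightarrow g'$ with $\beta_k \in \Gamma$. Then $u \circ g' = - u \circ g$, so that $g'g^{-1} \in \Lambda^-$. The elements $\sigma_{t_k} = \beta_k^{-1} g' g^{-1} \alpha_k$ satisfy \eqref{sigma}.

Using admissibility again, we find an open neighbourhood $\mathcal{N}$ of the identity such that $g_t^{-1} \Lambda g_t \cap \mathcal{N}\mathcal{N}^{-1} = \{1\}$ for $0 < t \leq 1$. For small $t$, therefore, $\sigma_t$ is the unique $\sigma \in \Lambda$ with $g_t^{-1} \sigma^{-1} m g_t \in \mathcal{N}$. This condition is open in $t$, so $\sigma_t = \sigma$ is constant for small $t$. By \eqref{sigma}, $\sigma$ reverses the orientation, and the hyperbolic distance between $\sigma(x+it)$ and $m(x+it)$ tends to zero. Hence
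$$\sigma(x) = m(x) = S(x).$$

There are uncountably many admissible $x \in I$, while $\Lambda^-$ is countable. So one and the same $\sigma$ occurs for uncountably many $x$. Write $\sigma(z) = L(\bar{z})$ with a real M\"obius transformation $L$. Then $S = L$ identically, and the irreducible curve $Z$ has the equation $w = L(z)$. For $z \in H$ this gives $\bar{z} = L(z)$, that is, $\sigma(z) = z$. An orientation reversing isometry with fixed points is the reflection in a geodesic. This geodesic contains $H$, and $u \circ \sigma = -u$. \hfill $\square$

\section{Proof of the corollaries}

\subsection{CM points} Let $u$ be as in Corollary \ref{cor1}. The discrete group $\Lambda$ of the previous section contains the reflection group ${\rm PGL}_2(\ZZ)$, which is a maximal discrete group of isometries (cf.\ \cite[Section 2.2]{GRS}) and fixes $u$. So $\Lambda^-$ is empty. By Theorem \ref{thm1}, no level set of $u$ contains an algebraic arc.

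We can assume that $K$ is a rectangle. The sets
$$Y_c := \{(x, y^2) \mid x + iy \in K, \, u(x+iy) = c\}, \qquad c \in \RR,$$
form a family definable in the o-minimal structure $\RR_{\rm an}$, and none of them contains a semialgebraic set of positive dimension. The theorem of Pila and Wilkie \cite[Theorem 1.9]{PW} states that, uniformly in a definable family, the rational points of height at most $T$ that lie on no connected semialgebraic subset of positive dimension number $O_{\varepsilon}(T^{\varepsilon})$. A CM point $(-b + i\sqrt{|D|})/(2a) \in K$ has $a, b \ll_K |D|^{1/2}$. It gives the rational point $(-b/(2a), |D|/(4a^2))$ of height $O_K(|D|)$, and Corollary \ref{cor1} follows. \hfill $\square$

\subsection{Central values} We normalize $u$ to be real-valued. For $\mathfrak{a} \in {\rm Cl}(D)$ let $z_{\mathfrak{a}}$ be the corresponding Heegner point in the standard fundamental domain; these points are distinct. By Waldspurger's formula \cite{Wal}, in the form given by Zhang \cite{Zh}, $L(1/2, u \times \theta_{\chi})$ is a positive multiple of
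$$\Bigl| \sum_{\mathfrak{a} \in {\rm Cl}(D)} \chi(\mathfrak{a}) u(z_{\mathfrak{a}})\Bigr|^2.$$
Suppose that this vanishes whenever $\chi|_C \neq 1$. By Fourier inversion, $\mathfrak{a} \mapsto u(z_{\mathfrak{a}})$ is constant on the cosets of $C$. Duke \cite{Du} proved that the $z_{\mathfrak{a}}$ equidistribute as $|D| \rightarrow \infty$, so for large $|D|$ at least half of them satisfy $\Im z_{\mathfrak{a}} \leq 3$. Some coset of $C$ then contains at least $|C|/2$ such classes. Corollary \ref{cor1} gives $|C| \ll |D|^{\varepsilon/2}$, a contradiction. This proves Corollary \ref{cor2}. \hfill $\square$ \\

It remains to prove the lemmas of Section \ref{key}.

\section{Proof of Lemma \ref{lem2}}\label{sec7}

\subsection{Coordinates} Here $x = \Re p$ is fixed. Let $\xi_1(z) = -2\ip{z-p}{x}$, and let $\xi_2$ be a local equation of $Z$ with $d\xi_2 \neq 0$. At $p$ we have $d\xi_1 \neq 0$, $d\xi_1(x) = 0$ and, by hypothesis, $d\xi_2(x) \neq 0$. We can therefore complete $\xi_1, \xi_2$ to holomorphic coordinates $\xi = (\xi_1, \ldots, \xi_n)$ centred at $p$ such that $d\xi_j(x) = 0$ for all $j \neq 2$. By \eqref{rho},
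\begin{equation}\label{rho2}
\rho = - \Re \xi_1 + O(|\xi|^2).
\end{equation}
The gradient of $\xi_1$ at $p$ is $-2x$. Hence the coefficient of $\partial_1\partial_j$ in $\Delta$ vanishes at $p$ for $j \neq 2$, and does not vanish for $j = 2$.

Let $\varphi$ be the holomorphic function that agrees with $u$ on $Z \cap \Xi$, and let $v = u - \varphi$. Near $p$ the function $v$ is holomorphic on $\Xi$, vanishes for $\xi_2 = 0$, and satisfies
\begin{equation}\label{goursat}
\partial_1\partial_2 v = \sum_{\substack{|\kappa| \leq 2\\ \partial^{\kappa} \neq \partial_1\partial_2}} c_{\kappa} \partial^{\kappa} v + f.
\end{equation}
The functions $c_{\kappa}$ and $f$ are holomorphic in a full neighbourhood of $p$, and
\begin{equation}\label{vanish}
c_{\kappa}(p) = 0 \quad \text{if } |\kappa| = 2 \text{ and } \kappa_1 \geq 1.
\end{equation}

\subsection{A majorant argument} Let $\delta > 0$ be small. We expand at the point $q = (\delta, 0, \ldots, 0) \in \Xi$ in the variables $t = \xi - q$, and we put
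$$r = (r_1, \ldots, r_n) := (2\delta, \delta^{2/3}, \ldots, \delta^{2/3}).$$
On formal power series we use a norm of the kind customary for the Goursat problem, cf.\ \cite{Wag}:
$$\Bigl\| \sum_{\gamma} a_{\gamma} t^{\gamma}\Bigr\| := \sum_{\gamma} |a_{\gamma}| \frac{\gamma!}{|\gamma|!} r^{\gamma}.$$
It is submultiplicative, since $\prod_j \binom{\gamma_j + \gamma_j'}{\gamma_j} \leq \binom{|\gamma| + |\gamma'|}{|\gamma|}$. By the multinomial theorem, a series of finite norm converges on
$$\mathcal{D} := \Bigl\{ \sum_j |t_j|/r_j < 1\Bigr\}.$$
Let $J$ denote integration from $0$ in $t_1$ and in $t_2$. For $|\kappa| \leq 2$, the operator $\partial^{\kappa}J$ sends $t^{\gamma}/\gamma!$ either to zero or to $t^{\gamma'}/\gamma'!$ with $\gamma' = \gamma + (1, 1, 0, \ldots, 0) - \kappa$. Thus it does not lower degrees, and
\begin{equation}\label{J}
\| \partial^{\kappa} J F\| \leq r_1r_2 r^{-\kappa} \| F \|.
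\end{equation}

Let $v_0(t) = v(\delta, t_2, \ldots, t_n)$. By \eqref{rho2}, and since $\delta^{4/3} = o(\delta)$, this function is holomorphic for $|t_j| < 2\delta^{2/3}$. So $v_0$ and its derivatives have finite norm. Put $W = \partial_1\partial_2 v$. As $v$ vanishes for $t_2 = 0$, we have $v = v_0 + JW$, and \eqref{goursat} becomes
$$W = \mathcal{K}W + F, \qquad \mathcal{K} := \sum_{\kappa} c_{\kappa} \partial^{\kappa} J, \qquad F := f + \sum_{\kappa} c_{\kappa} \partial^{\kappa} v_0,$$
where $\|F\| < \infty$. Uniformly in small $\delta$ we have $\|c_{\kappa}\| \ll 1$, and $\|c_{\kappa}\| \ll \delta^{2/3}$ in the cases \eqref{vanish}. By \eqref{J}, the individual terms of $\mathcal{K}$ have operator norm
$$\ll \begin{cases} \delta^{2/3} \cdot \delta^{-1/3}, & \partial^{\kappa} = \partial_1^2,\\ \delta^{2/3}, & \partial^{\kappa} = \partial_1\partial_j, \ j \geq 3,\\ \delta^{1/3}, & \partial^{\kappa} = \partial_i\partial_j, \ i, j \geq 2,\\ \delta^{2/3}, & |\kappa| \leq 1. \end{cases}$$
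We fix $\delta$ so small that $\|\mathcal{K}\| \leq 1/2$. Let $W_N$ be the Taylor polynomial of $W$ of degree $N$. Since $\mathcal{K}$ does not lower degrees, $\|W_N\| \leq \frac{1}{2}\|W_N\| + \|F\|$. Letting $N \rightarrow \infty$, we obtain $\|W\| \leq 2\|F\|$.

The Taylor series of $v$ at $q$ therefore converges on $\mathcal{D}$. This domain contains the closed segment from $q$ to $p$. The segment lies in $\Xi$ except for its endpoint $p$, and the sum of the series agrees with $v$ near each of its other points. As $p$ has small neighbourhoods whose intersection with $\Xi$ is connected, the sum continues $v$ across $p$. \hfill $\square$

\section{Proof of Lemma \ref{lem3}}

Locally on $Z^{\ast}$ there is a holomorphic unit normal $\nu$, determined up to sign by
$$\ip{\nu}{\nu} = 1, \qquad \nu \perp z, \qquad \nu \perp T_zZ.$$
The shape operator $\mathcal{S} = d\nu$ is an endomorphism of $T_zZ$, symmetric with respect to $\ip{\cdot}{\cdot}$. The function
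$$\Phi := (n-1) \operatorname{tr}(\mathcal{S}^2) - (\operatorname{tr} \mathcal{S})^2$$
does not depend on the sign of $\nu$ and is holomorphic on $Z^{\ast}$. Our aim is to show that it vanishes on $\Sigma$. \\

Let $z = x+iy \in \Sigma$, so that $\ip{x}{x} = \ip{x}{y} = 0$ and $\ip{y}{y} = 1$. Since $0 \neq x \in T_zZ$, we see from \eqref{rho} that
$$T_z\Sigma = \{\zeta \in T_zZ \mid \Re \ip{x}{\zeta} = 0\}.$$
This real hyperplane contains the complex hyperplane $E := T_zZ \cap x^{\perp} = \{z, x, \nu\}^{\perp}$.

\emph{Step 1: $\Im \nu$ is a multiple of $x$.} On $\Sigma$ we have $\ip{\nu}{x} = 0$, and hence also $\ip{\nu}{y} = 0$. We differentiate the first identity in a direction $\zeta \in E$. As $\ip{\nu}{\zeta} = 0$, this gives
$$\ip{\mathcal{S}\zeta}{x} + \tfrac{1}{2} \ip{\nu}{\bar{\zeta}} = 0.$$
One term is linear in $\zeta$ and the other is antilinear, so both vanish. Thus $\bar{\nu} \in E^{\perp}$, say $\bar{\nu} = \alpha \nu + \beta x + \gamma y$. Pairing with $y$ gives $\gamma = 0$, and then $\ip{\bar{\nu}}{\bar{\nu}} = 1$ gives $\alpha = \pm 1$. If $\alpha = -1$, then $\Re \nu \in \RR x$, and so $1 = \ip{\nu}{\nu} = -\ip{\Im \nu}{\Im \nu}$. This is impossible, because the form is positive semi-definite on the real vectors orthogonal to $x$. Hence $\alpha = 1$, and
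\begin{equation}\label{imnu}
\Im \nu = \tau x
\end{equation}
for a smooth real function $\tau$ on $\Sigma$.

\emph{Step 2: $N := \mathcal{S} - i\tau$ is nilpotent.} Differentiating \eqref{imnu}, we obtain
\begin{equation}\label{imN}
\Im (N\zeta) \in \RR x \qquad (\zeta \in T_z\Sigma).
\end{equation}
For $\zeta \in E$ we can apply this to $\zeta$ and $i\zeta$, so that $N(E) \subseteq \CC x$. For any $\zeta \in T_z\Sigma$ we have $N\zeta \perp z$, and by \eqref{imN}
$$0 = \Re \ip{N\zeta}{z} = \ip{\Re (N\zeta)}{x} - \ip{\Im (N\zeta)}{y} = \ip{N\zeta}{x}.$$
Since $T_z\Sigma$ spans $T_zZ$ over $\CC$, we conclude $N(T_zZ) \subseteq E$. By symmetry and non-degeneracy this also gives $Nx = 0$. Hence $N^3 = 0$. \\

All eigenvalues of $\mathcal{S}$ thus equal $i\tau$, and $\Phi = 0$ on $\Sigma$. A holomorphic function that vanishes on a real hypersurface of the connected manifold $Z^{\ast}$ vanishes identically. On $H \cap Z^{\ast}$ we have $\Phi = \sum_{i < j} (k_i - k_j)^2$ with the real principal curvatures $k_j$. So $H$ is totally umbilical. By the classical description of such hypersurfaces for $n \geq 3$, it lies in an affine hyperplane $\ip{z}{e} = c$ with $0 \neq e \in V$ and $c \in \RR$. Then so does $Z$. For $z \in \Sigma$ the tangent vector $x$ is orthogonal to $e$, whence $c = \Re\ip{z}{e} = 0$. Therefore $H \subseteq e^{\perp}$ is totally geodesic. \hfill $\square$

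\section{Proof of Lemma \ref{lem4}}

The set $B$ consists of the points $x+iy$, where $y$ is a unit spacelike vector and $x \in y^{\perp}$ is a null vector with $x_0 > 0$. The group $G = {\rm SO}^0(n, 1)$ is transitive on the vectors $y$. The stabilizer of $y$ contains ${\rm SO}^0(n-1, 1)$, which for $n \geq 3$ is transitive on the vectors $x$. So $B = G/G_1$, where $G_1$ contains a unipotent group $\RR^{n-2}$ and is not compact.

By Moore's theorem \cite{Mo}, a lattice in $G$ acts ergodically on the quotient by any closed non-compact subgroup. In particular $\Gamma \cap G$ has a dense orbit in $B$.

Let $f$ be holomorphic and $\Gamma$-invariant on $\Xi$, and suppose that it extends to a connected neighbourhood $U$ of a point of $B$. If $q$ and $\gamma q$ lie in $U \cap B$ for some $\gamma \in \Gamma$, then $f(\gamma q) = f(q)$, as we see by approaching $q$ from inside $\Xi$. Hence $f$ is constant on the real hypersurface $U \cap B$. It is then constant on $U$, and so on $\Xi$. \hfill $\square$

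\section{Proof of Lemma \ref{lem5}}\label{sec10}

\subsection{Proof of part (a)} Applying \eqref{equiv} with $g(\zeta) = \Re z + \zeta \Im z$, we reduce to the case $z = i$. We pass to the disc model, where $i$ becomes $0$ and the differential equation reads
\begin{equation}\label{disc}
(1 - zw)^2 \partial_z\partial_w v = -\lambda v, \qquad |z|, |w| < 1.
\end{equation}
Write $v(0, w) = \sum_{m \geq 0} a_m w^m$. Setting $z = 0$ in \eqref{disc} and integrating, we get
\begin{equation}\label{series}
\partial_z v(0, w) = \partial_z v(0, 0) - \lambda \sum_{m \geq 0} \frac{a_m}{m+1} w^{m+1}.
\end{equation}
Each coefficient is a multiple of a derivative of $v$ at the origin, hence a bounded continuous function on $\mathcal{E}_M$. It suffices to show that \eqref{series} converges uniformly for $v \in \mathcal{E}_M$ and $|w| \leq 1$.

The monomials $z^jw^{j+m}$ in the Taylor series of $v$ add up to $w^m G_m(zw)$, say, where $G_m(0) = a_m$. By \eqref{disc},
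$$\big(t^{m+1} G_m'(t)\big)' = -\lambda t^m (1-t)^{-2} G_m(t).$$
Integrating twice, we obtain for $0 < t < 1$ that
$$\sup_{[0, t]} |G_m - a_m| \leq \frac{\lambda}{(m+1)(1-t)} \sup_{[0, t]}|G_m|.$$
Let $N \geq 6\lambda + 1$, $t = 1 - 3\lambda/N$ and $N \leq m < 2N$. Then the fraction is at most $1/3$, so that $|G_m(t)| \geq |a_m|/2$. Moreover $t^m \geq e^{-12\lambda}$. The numbers $t^{m/2}G_m(t)$ are Fourier coefficients of $v$ on the circle of radius $t^{1/2}$. Parseval's identity gives
$$\sum_{N \leq m < 2N} |a_m|^2 \ll M^2, \quad \text{and hence} \quad \sum_{m \geq N} \frac{|a_m|}{m+1} \ll \frac{M}{N^{1/2}}$$
by the Cauchy--Schwarz inequality. This proves (a).

\subsection{Proof of part (b)} We return to the upper half-plane, with coordinate $x+iy$, and write $\lambda = 1/4 - \mu^2$. Let $\hat{v}(\xi, y)$ be the distributional Fourier transform of $v$ in $x$. On $\xi > 0$ it satisfies Bessel's equation in $y$, so that
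$$\hat{v}(\xi, y) = c(\xi) \sqrt{y} K_{\mu}(\xi y) + d(\xi) \sqrt{y} I_{\mu}(\xi y)$$
with distributions $c, d$. Up to a constant factor, $d$ is the Wronskian in $y$ of $\hat{v}$ and $\sqrt{y}K_{\mu}(\xi y)$. We pair it with a test function and let $y \rightarrow \infty$. Since $v$ and $y\partial_y v$ are bounded while $K_{\mu}$ and its derivatives decay exponentially, we find $d = 0$.

Let $\psi \in C_c^{\infty}((0, \infty))$, and let $v_{\psi}$ be the function with Fourier transform $\psi \hat{v}$. It is the convolution of $v$ in $x$ with a Schwartz function, hence a bounded and locally uniform limit of linear combinations of horizontal translates of $v$. Translations fix $\infty$. By part (a), \eqref{equiv} and the hypothesis, we have $A_{v_{\psi}}(\cdot, \infty) = 0$.

On the other hand, up to a constant factor, the holomorphic extension of $v_{\psi}$ is obtained by applying the compactly supported distribution $c\psi$ to
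$$W_{\xi}(z, w) := \sqrt{y} K_{\mu}(\xi y) e^{i\xi x}, \qquad x = \frac{z+w}{2}, \quad y = \frac{z-w}{2i}.$$
As $w \rightarrow -i\infty$, the asymptotic formula for the Bessel function gives
$$W_{\xi}(z, w) \longrightarrow \sqrt{\frac{\pi}{2\xi}} \, e^{i\xi z},$$
uniformly for $z$ in compact sets and $\xi$ in a complex neighbourhood of the support of $\psi$. By Cauchy's formula all derivatives in $z$ and $\xi$ converge as well. Hence $c\psi$ annihilates $\xi^{1/2}e^{i\xi z}$ for every $z \in \HH$, and so $c\psi = 0$.

As $\psi$ was arbitrary, $\hat{v}$ vanishes on $\xi > 0$. Since $v$ is real-valued, it also vanishes on $\xi < 0$. Thus $v$ is a bounded polynomial in $x$ for each $y$, and depends on $y$ alone. For $\lambda > 0$ the equation $y^2v'' + \lambda v = 0$ has no bounded solution on $(0, \infty)$ other than zero. \hfill $\square$

\end{document}
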